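\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}[1]{\lVert #1\rVert_0}
\newcommand{\mi}{m_{\mathrm{in}}}
\newcommand{\mo}{m_{\mathrm{out}}}
\newcommand{\FSMM}{\mathsf{FSMM}}
\DeclareMathOperator{\poly}{poly}

\title{Output-Sparse Matrix Multiplication with Exponent $1/4$\\ Using Batch Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
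We give a deterministic algorithm that multiplies two integer matrices with $\mi$ non-zero entries, whose product is promised to have at most $\mo$ non-zero entries, in time $\Ot(\mi\mo^{1/4+\eps}+\mo^{C})$. Here $\eps>0$ is any constant and $C$ depends only on $\eps$. The algorithm of Abboud, Bringmann, Fischer, and K\"unnemann (SODA, 2024) needs time $\mi\mo^{1/3}$ even if $\omega=2$, so we lower this exponent from $1/3$ to $1/4+\eps$ when $\mo$ is a sufficiently small power of $\mi$.

The algorithm rests on a space--query trade-off that holds for \emph{every} matrix. Let $M$ be an $x\times z$ matrix with $x\le z$, and let $\tau\in[0,1]$. Given $\poly(z)$ many vectors $v$, we spend roughly $x^{\tau}z^{1-\tau}$ time per vector, and can then report any entry of any product $vM$ in roughly $x^{\tau}$ time. For a single vector and a typical $M$, no linear data structure achieves such a trade-off.

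We also compute the Hamming distances between a pattern of length $d$ and a text of length $n$ in time $\Ot(nd^{0.382}+\poly(d))$, and the $(\min,+)$ product of an $n\times d$ matrix and a $d\times d$ matrix in time $\Ot(nd^{1.829}+\poly(d))$.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

In the \emph{Fully Sparse Matrix Multiplication Problem} ($\FSMM$), we are given matrices $A,B$ with at most $\mi$ non-zero entries in total, and a bound $\mo$ on the number of non-zero entries of $AB$. The goal is to compute $AB$. The basic question is how much work must be spent on each input entry, as a function of $\mo$.

Recent work has largely settled one half of this question. Abboud, Bringmann, Fischer, and K\"unnemann~\cite{ABFK24} gave a randomized reduction from $\FSMM$ to products whose \emph{entire} output has about $\mo$ entries. Bennett, Gajulapalli, Golovnev, and Warton~\cite{BGGW25} obtained such a reduction from compressed sensing and observed that it is optimal. Graia~\cite{Gra26} made it deterministic.

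The other half is to compute these products, which have sparse inputs and a small output. For this, \cite{ABFK24,BGGW25} use the method of Yuster and Zwick~\cite{YZ05}, which multiplies the sparse part na\"ively and treats the rest as dense. In this work we give a faster method for the case where the output is much smaller than the input.

\subsection{Our Work}

We work with integers of absolute value at most $U$, or with a finite field of order at most $U$. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $U$ and in the input size. Our main result is the following.

\begin{maintheorem}[Deterministic FSMM]\label{thm:fsmm}
For every constant $\eps\in(0,1]$ there is a constant $C=2^{O(1/\eps)}$ and a deterministic algorithm that solves $\FSMM$ over the integers or over a finite field in time
\[
\Ot\bigl(\mi\cdot\mo^{1/4+\eps}+\mo^{C}\bigr).
\]
\end{maintheorem}

The same bound follows for Boolean products. If no bound on the output sparsity is supplied, one can double a guess for it and check each candidate with Freivalds's algorithm~\cite{Fre79}. This gives a randomized algorithm with the same running time.

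Theorem~\ref{thm:fsmm} comes from a general result about products in which one dimension is much larger than the other two.

\begin{maintheorem}[Batched products]\label{thm:batch}
For every constant $\eps\in(0,1]$ there is a constant $C=2^{O(1/\eps)}$ such that the following holds. Let $x\le z$, let $\tau\in[0,1]$, and let $W\subseteq[n]\times[z]$. Let $V\in\Z^{n\times x}$ and $M\in\Z^{x\times z}$, and let $B\in\Z^{n\times z}$ be supported on $W$. Then each of
\begin{enumerate}
\item[(i)] the entries of $VM$ at the positions in $W$,
\item[(ii)] the product $V^TB$,
\item[(iii)] the product $BM^T$
\end{enumerate}
can be computed deterministically in time
\[
\Ot\bigl((|W|+nz^{1-\tau})\cdot x^{\tau}z^{\eps}+z^{C}\bigr).
\]
\end{maintheorem}

Up to the factor $z^\eps$, the endpoint $\tau=1$ is the na\"ive algorithm. The endpoint $\tau=0$ is the theorem of Lotti and Romani~\cite{LR83} that very rectangular dense products take almost linear time. The content of Theorem~\ref{thm:batch} is the range in between.

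For example, suppose that $W$ has $s$ positions per row, and choose $\tau$ with $z^{1-\tau}=s$. The cost per row is then roughly
\[
s\cdot x^{1-\log s/\log z},
\]
compared with $sx$ for the na\"ive algorithm and at least $z$ for a dense one. For $x=z^\alpha$, $s=z^\beta$, and $n\ge z^C$, this is polynomially better than both for \emph{all} constants $\alpha,\beta\in(0,1)$, once $\eps$ is small enough.

Our results have three limitations. First, $C$ is very large, and we get no improvement when $\mo$ is comparable to $\mi$. Second, unlike the reductions in~\cite{BGGW25,Gra26}, our algorithms are not shown to work over arbitrary rings. Third, the deterministic algorithm relies on the promise $\mo$, so it does not derandomize Freivalds's algorithm.

\subsection{Applications and Comparison with Prior Work}

For $\mo\le\mi$, the algorithm of~\cite{ABFK24} runs in time roughly $\mi\mo^{0.346}$ with the dense matrix multiplication bounds available at the time. Better dense algorithms, such as those behind the recent bound $\omega\le9/4$~\cite{Ope26}, can lower this to $\mi\mo^{1/3}$. They cannot lower it further, since that is its value when $\omega=2$. Abboud et al.\ showed that their bound is optimal under a hypothesis about triangle detection in unbalanced graphs. Their hard instances are products $V^TB$ as in Theorem~\ref{thm:batch}, with $z=x^2$ and with $x$ non-zero entries in each row of $B$. The na\"ive and dense algorithms both spend about $x^2$ time per row on these instances. We spend about $x^{3/2}$.

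The work closest to ours in technique is that of Alman and Vassilevska Williams~\cite{AV26}. They were the first to compute selected entries of a matrix product polynomially faster than both the na\"ive and dense algorithms, and they deduced faster algorithms for 3SUM and All-Pairs Shortest Paths. They treat $N\times D$ by $D\times N$ products with $D\le N^{0.12}$. Majdoddin~\cite{Maj26} extended the range to $D\le N^{0.172}$, and Karingula and Lovett~\cite{KL26} simplified the proof. These ranges require both outer dimensions to be large powers of the inner one, and they do not include the case $z=x^2$. Theorem~\ref{thm:batch} requires only $n$ to be large. It allows every $x\le z$ and every density of $W$. In exchange, it says little about the balanced problems that motivate~\cite{AV26}.

In Section~\ref{sec:apps} we give three further consequences.
\begin{itemize}
\item \emph{Linear data structures.} For most $x\times x^2$ matrices $M$ over $\F_2$, a linear data structure for the entries of $vM$ that uses $x^2/2$ bits needs $\Omega(x/\log x)$ probes. For $\poly(x)$ unrelated vectors stored together, $O(x^{3/2+\eps})$ bits per vector and $O(x^{1/2+\eps})$ probes suffice. So the direct sum property fails by a polynomial factor in this model.
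\item \emph{Text-to-pattern Hamming distances.} For a text of length $n$ and a pattern of length $d$, the classical bound is $\Ot(n\sqrt d)$~\cite{Abr87,CJVX23}. We obtain $\Ot(nd^{0.382}+\poly(d))$.
\item \emph{$(\min,+)$ products.} We multiply an $n\times d$ matrix by a $d\times d$ matrix in time $\Ot(nd^{1.829}+\poly(d))$. That some exponent below $2$ is possible was shown in~\cite{AV26}.
\end{itemize}

\subsection{Technical Overview}

We describe the data structure behind Theorem~\ref{thm:batch}(i). It stores a batch of vectors $v$ of length $x$, and reports entries of the products $vM$.

\paragraph{The trade-off for Kronecker products.}
Suppose first that $M=M_1\otimes M_2$, where $M_1$ is $x^{1-\tau}\times z^{1-\tau}$ and $M_2$ is $x^{\tau}\times z^{\tau}$. We can store $v(M_1\otimes I)$, which has $x^\tau z^{1-\tau}$ entries, and apply one column of $M_2$ at query time. This costs $x^\tau$ operations. A general matrix has no such factorization. We show that on a large batch of vectors it nevertheless admits the same trade-off.

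\paragraph{Overlaying many filters on one array.}
Consider an array with $r\ell$ axes, split into $r$ groups of $\ell$. A \emph{class} chooses one axis from each group. Each of the $\ell^r$ classes has an arbitrary \emph{filter}, which is a function of its $r$ axes. A query asks for the inner product of a filter with a slice of the array along the axes of its class.

We add all the filters into one function $\mu$. Taking a finite difference of $\mu$ along each axis of a class removes every other filter, because every other class misses one of these axes. This writes a query as a signed sum of $2^r$ terms. Each term refers to its class only through the axes being summed over, so different classes can share partial sums. We tabulate the partial sums over $(1-\tau)r$ axes, and sum over the remaining $\tau r$ axes at query time.

The cancellation is closely related to the identities of Sch\"onhage~\cite{Sch81} and Strassen~\cite{Str87}. The idea of cutting such an expansion at a threshold, tabulating one side, and evaluating the other on demand is from~\cite{AV26}.

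\paragraph{Separating the rows.}
So far all classes read the same array, and each class has just one filter. We need each class to have its own array and to use all $z$ columns of $M$. We encode the $\ell^r\approx z$ arrays with a Reed--Muller code of length about $z$, and build one overlay at each position of the code. The array of a given class can be decoded from any one of $z$ disjoint short sets of positions. At the positions in the $j$th set, we give that class the $j$th column of $M$ as its filter. The filter is the same throughout the set, so it commutes with decoding.

Disjoint decoding sets are what make Reed--Muller codes useful as batch codes~\cite{IKOS04}, and the use of coding to solve many instances at once goes back to Uhlig~\cite{Uhl74}. The step also parallels the separation of a shared input in~\cite{Ope26} (see~\cite{Li26}). We use a locally decodable code because each query must touch few positions.

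\paragraph{From batches to sparse outputs.}
Parts (ii) and (iii) of Theorem~\ref{thm:batch} follow from part (i) by differentiation. To multiply sparse matrices with an $x\times z$ output, we use part (ii) in place of dense multiplication in the method of Yuster and Zwick. The cost per input entry becomes the number $s$ with $1/\log s=1/\log x+1/\log z$, and this is at most $(xz)^{1/4}$. Compressed sensing then reduces $\FSMM$ to the case $xz\approx\mo$.

\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$, and $\nnz{A}$ for the number of non-zero entries of $A$. Logarithms are to base $2$. Algorithms run on a word RAM, and sparse matrices are lists of their non-zero entries. We assume $U\ge2$ and $\mo\ge1$. Hidden constants, including the exponents of logarithmic factors, may depend on $\eps$.

\subsection{Matrix Multiplication}

Summing outer products gives the following standard bound~\cite{Gus78}.

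\begin{proposition}\label{prop:naive}
If every column of $A$ has at most $s$ non-zero entries, where $s\ge1$, then $\nnz{AB}\le s\nnz{B}$, and $AB$ can be computed in time $\Ot(\nnz{A}+s\nnz{B})$.
\end{proposition}

We use two results from the literature. The first lets us pass between the three products in Theorem~\ref{thm:batch}.

\begin{theorem}[{\cite{BS83}}]\label{thm:bs}
Given a division-free straight-line program of size $T$ that computes a polynomial over a field, one can construct in time $\Ot(T)$ a program of size $O(T)$ that computes all of its first partial derivatives.
\end{theorem}

The second is Graia's nested recovery procedure, which is built from the compressed sensing scheme in~\cite[Theorem 3.2]{BGGW25}.

\begin{theorem}[{\cite[Section 3]{Gra26}}]\label{thm:graia}
Let $R$ be a ring and let $\alpha>0$ be a constant. Given $N$ and $K$, one can deterministically construct, in time $\Ot(N)$, a list of $O(\log N)$ pairs $(H_i,G_i)$ of binary matrices with the following properties.
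\begin{enumerate}
\item Each matrix has $N$ columns, and each column has $\poly(\log N)$ non-zero entries.
\item The number of rows of $H_i$ times the number of rows of $G_i$ is at most $K^{1+\alpha}\poly(\log N)$.
\item Every $P\in R^{N\times N}$ with $\nnz{P}\le K$ can be recovered deterministically from the matrices $H_iPG_i^T$ using $K^{1+\alpha}\poly(\log N)$ ring and word operations.
\end{enumerate}
\end{theorem}

\subsection{Reed--Muller Codes}

We need only the standard local decoding identity.

\begin{lemma}\label{lem:rm}
Let $g\ge2$, let $\F$ be a field of order $Q\ge g$, and let $\Lambda\subseteq\F$ have size $\lfloor Q/g\rfloor$. Every $f\colon\Lambda^g\to\F$ has an extension $\hat f\colon\F^g\to\F$ such that
\[
f(\pi)=-\sum_{\lambda\in\F\setminus\{0\}}\hat f(\pi+\lambda\delta)
\qquad\text{for all }\pi\in\Lambda^g\text{ and }\delta\in\F^g .
\]
The map $f\mapsto\hat f$ is linear and takes $O(gQ^{g+1})$ field operations.
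\end{lemma}

\begin{proof}
Let $\hat f$ be the interpolating polynomial of degree less than $|\Lambda|$ in each variable. Extending one variable at a time by Lagrange interpolation gives the operation count. The total degree of $\hat f$ is at most $g(|\Lambda|-1)\le Q-2$. Since $\sum_{\lambda\in\F}\lambda^e=0$ for $0\le e\le Q-2$, we get $\sum_{\lambda\in\F}\hat f(\pi+\lambda\delta)=0$.
\end{proof}

\section{Batched Products}\label{sec:batch}

In Section~\ref{sec:overlay} we build a data structure for many filters on one array. In Section~\ref{sec:separate} we combine it with Lemma~\ref{lem:rm} to handle an arbitrary matrix over a suitable finite field. In Section~\ref{sec:integers} we deduce Theorem~\ref{thm:batch}.

\subsection{Overlaying Filters}\label{sec:overlay}

Fix a field $\F$ and integers $r\ge1$ and $1\le q\le\ell$. For assignments $t,u$ of values to coordinates, we write $t\succeq u$ if $t$ extends $u$.

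\begin{definition}
The set of \emph{axes} is $E:=[r]\times[\ell]$, and an \emph{array} is a function $v\colon[q]^E\to\F$. A \emph{class} is a tuple $h\in[\ell]^r$. Its set of axes is
\[
S_h:=\{(1,h_1),\ldots,(r,h_r)\},
\]
and we identify $[q]^{S_h}$ with $[q]^r$. Each class has a \emph{filter} $w_h\colon[q]^r\to\F$. A \emph{query} is a pair $(h,u)$ with $u\in[q]^{E\setminus S_h}$, and its \emph{answer} is
\[
\sum_{t\in[q]^E:\ t\succeq u}v(t)\,w_h(t|_{S_h}).
\]
\end{definition}

\begin{lemma}\label{lem:overlay}
For every integer $b$ with $0\le b\le r$, there is a data structure with the following properties.
\begin{enumerate}
\item It preprocesses the filters using $O(\ell^r(q+1)^{r\ell})$ field operations.
\item It turns any array $v$ into a table of linear forms in $v$, using $O(q\cdot3^r\ell^bq^{r\ell-b})$ field operations.
\item The answer to each query is a linear combination of at most $2^rq^{r-b}$ table entries. Up to sign, each coefficient is $1$ or a value computed during preprocessing.
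\end{enumerate}
The operations performed and the entries accessed do not depend on the values of the array or the filters.
\end{lemma}

\begin{proof}
Extend each $w_h$ to $\{0,\ldots,q\}^r$ by letting it vanish whenever some coordinate is $0$. During preprocessing we tabulate
\[
\mu(t):=\sum_{h\in[\ell]^r}w_h(t|_{S_h})\qquad\text{for all }t\in\{0,\ldots,q\}^E .
\]
This gives the first property.

Let $F\subseteq E$, and let $t$ be an assignment whose domain contains $E\setminus F$. Write $t^F\in\{0,\ldots,q\}^E$ for the assignment that is $0$ on $F$ and agrees with $t$ elsewhere. We claim that for every class $h$ and every $t\in[q]^E$,
\begin{equation}\label{eq:mobius}
w_h(t|_{S_h})=\sum_{F\subseteq S_h}(-1)^{|F|}\mu(t^F).
\end{equation}
Consider the contribution of a class $h'$ to the right-hand side. If $h'\ne h$, then there is an axis $e\in S_h\setminus S_{h'}$. For $e\notin F$, the contributions of $h'$ to the terms $F$ and $F\cup\{e\}$ cancel. If $h'=h$, then the contribution vanishes unless $F=\emptyset$. This proves~\eqref{eq:mobius}.

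We next define the table. Call $G\subseteq E$ \emph{admissible} if $|G|\le b$ and $G\subseteq S_h$ for some class $h$. For every admissible $G$, every $F\subseteq G$, and every $y\in[q]^{E\setminus G}$, store
\[
X_G(y):=\sum_{t\succeq y}v(t),\qquad
Y_{F,G}(y):=\sum_{t\succeq y}v(t)\,\mu(t^F),
\]
where $t$ ranges over $[q]^E$. There are $\binom rc\ell^c$ admissible sets of size $c$. Because $q\le\ell$, the number of table entries is at most
\[
\sum_{c=0}^{b}\binom rc\ell^c(1+2^c)q^{r\ell-c}
\le 2\cdot3^r\,\ell^bq^{r\ell-b}.
\]

We fill the table in order of increasing $|G|$, starting from $X_\emptyset=v$. For $e\in G$ and $a\in[q]$, let $(y,a)$ be the extension of $y$ that assigns $a$ to $e$. Then
\begin{align*}
X_G(y)&=\sum_{a\in[q]}X_{G\setminus\{e\}}(y,a)&&\text{for any }e\in G,\\
Y_{G,G}(y)&=X_G(y)\,\mu(y^G),\\
Y_{F,G}(y)&=\sum_{a\in[q]}Y_{F,G\setminus\{e\}}(y,a)&&\text{for any }e\in G\setminus F.
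\end{align*}
Subsets of admissible sets are admissible, so each entry costs $O(q)$ operations. This gives the second property.

Finally, consider a query $(h,u)$. By~\eqref{eq:mobius}, its answer is $\sum_{F\subseteq S_h}(-1)^{|F|}T_F$, where
\[
T_F:=\sum_{t\succeq u}v(t)\,\mu(t^F).
\]
If $|F|\le b$, choose $G$ with $F\subseteq G\subseteq S_h$ and $|G|=b$. Grouping the assignments $t$ by their restriction to $E\setminus G$ gives
\[
T_F=\sum_{y\in[q]^{E\setminus G}:\ y\succeq u}Y_{F,G}(y).
\]
If $|F|>b$, choose $G\subseteq F$ with $|G|=b$. Now $t^F$ does not depend on $t|_G$, so
\[
T_F=\sum_{y\in[q]^{E\setminus G}:\ y\succeq u}X_G(y)\,\mu(y^F).
\]
In both cases the sum has $q^{|S_h\setminus G|}=q^{r-b}$ terms. There are $2^r$ sets $F$, which gives the third property.
\end{proof}

\subsection{A Data Structure for Every Matrix}\label{sec:separate}

\begin{theorem}\label{thm:ds}
Let $\eps\in(0,1]$ be a constant, and set
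\[
g:=1+\lceil4/\eps\rceil,\qquad \ell:=2^g,\qquad C:=2\ell+3 .
\]
Let $z$ be sufficiently large, let $1\le x\le z$, and let $\tau\in[0,1]$. Let $\F$ be a field whose order $Q$ satisfies $z^{1/(g-1)}\le Q\le2z^{1/(g-1)}$. Then there is a batch size $N=O(z^{\ell})$ and a data structure with the following properties.
\begin{enumerate}
\item It preprocesses any $M\in\F^{x\times z}$ using $O(z^C)$ field operations.
\item It turns any $V\in\F^{N\times x}$ into a table of linear forms in $V$, using $O(Nx^\tau z^{1-\tau+\eps})$ field operations.
\item Each entry of $VM$ is a linear combination of $O(x^\tau z^\eps)$ table entries. Up to sign, each coefficient is $1$ or a value computed during preprocessing.
\end{enumerate}
The operations performed and the entries accessed do not depend on the values in $V$ or $M$.
\end{theorem}

\begin{proof}
We start with the parameters. Set
\[
r:=\lceil(\log z)/g\rceil,\qquad q:=\lceil x^{1/r}\rceil,\qquad b:=\lceil(1-\tau)r\rceil .
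\]
Then $z\le\ell^r\le\ell z$ and $2^r\le2z^{1/g}\le2Q$. Also $q\le\ell$ and $x\le q^r\le2^rx$. It follows that
\begin{equation}\label{eq:params}
q^{r-b}=O(Qx^\tau),\qquad \ell^b=O(z^{1-\tau}),\qquad Q^g=O(Qz),\qquad Q^4=O(z^\eps).
\end{equation}

Let $N:=\ell^rq^{r\ell-r}$, so that $N\le\ell^{r\ell}=O(z^\ell)$. This is the number of queries $(h,u)$ in Section~\ref{sec:overlay}, and we use them to index the rows of $V$. After padding with zeros, we index the columns of $V$ and the rows of $M$ by $[q]^r$. The rows of $V$ that belong to class $h$ then form an array $v_h$, defined by
\[
v_h(t):=V\bigl[(h,t|_{E\setminus S_h}),\ t|_{S_h}\bigr].
\]

Take $\Lambda$ as in Lemma~\ref{lem:rm}. For large $z$ we have
\[
|\Lambda|^g\ge(Q/2g)^g\ge zQ/(2g)^g\ge\ell z\ge\ell^r .
\]
So we can give the classes distinct points $\pi_h\in\Lambda^g$. Since $Q^{g-1}\ge z$, we can also choose distinct vectors $\delta_1,\ldots,\delta_z\in\F^g$ whose first coordinate is $1$. Let
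\[
L_{h,j}:=\{\pi_h+\lambda\delta_j:\lambda\in\F\setminus\{0\}\}.
\]
No two of the $\delta_j$ are parallel. Hence for each $h$, the sets $L_{h,1},\ldots,L_{h,z}$ are pairwise disjoint. This makes the filters in Algorithm~\ref{alg:ds} well defined.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{Matrices $M\in\F^{x\times z}$ and $V\in\F^{N\times x}$.}
\KwOut{A table for the entries of $VM$.}
For each $p\in\F^g$ and each class $h$, let $w_{p,h}$ be the $j$th column of $M$ if $p\in L_{h,j}$, and let $w_{p,h}:=0$ if there is no such $j$.\;
For each $p$, preprocess the filters $(w_{p,h})_h$ using Lemma~\ref{lem:overlay}.\;
For each $t\in[q]^E$, let $f_t\colon\Lambda^g\to\F$ send each $\pi_h$ to $v_h(t)$ and all other points to $0$. Compute $\hat f_t$ using Lemma~\ref{lem:rm}.\;
For each $p$, build the table of Lemma~\ref{lem:overlay} for the array $t\mapsto\hat f_t(p)$ and the filters $(w_{p,h})_h$.\;
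\KwRet the union of these $Q^g$ tables.
\caption{Building the data structure. Lines 1 and 2 depend only on $M$.}\label{alg:ds}
\end{algorithm}

We next show how to read off an entry of $VM$. By Lemma~\ref{lem:rm}, we have $v_h(t)=-\sum_{p\in L_{h,j}}\hat f_t(p)$ for all $h$, $j$, and $t$. Therefore
\begin{equation}\label{eq:decode}
(VM)[(h,u),j]
=\sum_{t\succeq u}v_h(t)\,M[t|_{S_h},j]
=-\sum_{p\in L_{h,j}}\ \sum_{t\succeq u}\hat f_t(p)\,w_{p,h}(t|_{S_h}).
\end{equation}
The inner sum on the right is the answer to the query $(h,u)$ in the table at position $p$. By Lemma~\ref{lem:overlay} and~\eqref{eq:params}, the number of table entries used in~\eqref{eq:decode} is at most
\[
Q\cdot2^rq^{r-b}=O(Q^3x^\tau)=O(x^\tau z^\eps).
\]

It remains to count the operations in Algorithm~\ref{alg:ds}. Since $q+1\le\ell^2$ and $Q^g=O(z^2)$, lines 1 and 2 take
\[
O\bigl(Q^g\ell^r(q+1)^{r\ell}\bigr)=O(z^{2\ell+3})
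\]
operations. Line 3 takes
\[
O(q^{r\ell}Q^{g+1})=N\cdot O(Q^2q^r)=N\cdot O(Q^3x)
\]
operations, and $x\le x^\tau z^{1-\tau}$. Finally, $q=O(1)$ and $3^r=O(Q^2)$, so line 4 takes
\[
O\bigl(Q^g\,3^r\ell^bq^{r\ell-b}\bigr)
=N\cdot O\bigl(Q\cdot3^r\ell^bq^{r-b}\bigr)
=N\cdot O(Q^4x^\tau z^{1-\tau})
\]
operations. The claimed bounds follow from $Q^4=O(z^\eps)$.
\end{proof}

\subsection{The Three Products over the Integers}\label{sec:integers}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Let $g,\ell,C$ be as in Theorem~\ref{thm:ds}. If $z$ is below a constant depending on $\eps$, then the na\"ive algorithms suffice. So we assume that $z$ is large.

We first work over a field $\F$ as in Theorem~\ref{thm:ds}. Preprocess $M$ once, split the rows of $V$ into batches of size $N$, build a table for each batch, and read off the entries in $W$. Padding the last batch adds $O(Nz^2)=O(z^C)$ operations. Because the operations do not depend on the values in $V$ and $M$, this is a division-free straight-line program of size
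\[
T=O\bigl((|W|+nz^{1-\tau})x^\tau z^\eps+z^C\bigr)
\]
for product (i). Its gates are indexed by explicit tuples of $O(\log(nz))$ bits, and it can be written down in time $\Ot(T)$.

With $O(|W|)$ more gates, the program computes the polynomial
\[
\Psi(V,M,B):=\sum_{(i,j)\in W}B[i,j]\cdot(VM)[i,j].
\]
We have
\[
\frac{\partial\Psi}{\partial M[k,j]}=(V^TB)[k,j],
\qquad
\frac{\partial\Psi}{\partial V[i,k]}=(BM^T)[i,k].
\]
By Theorem~\ref{thm:bs}, products (ii) and (iii) also take time $\Ot(T)$ over $\F$. In each case the matrix that does not occur in the product can be set to zero.

We now turn to the integers. All three products are bilinear. Splitting the entries by sign and by binary digit therefore reduces each one to $O(\log^2U)$ products of $0/1$ matrices, with the same set $W$.

Split the $n$ rows into $\lceil n/z^C\rceil$ blocks of at most $z^C$ rows. Within a block, every output entry lies between $0$ and $z^C$. By the prime number theorem, the interval $[z^{1/(g-1)},2z^{1/(g-1)}]$ contains $gC$ distinct primes when $z$ is large, and their product exceeds $z^C$. We solve each block modulo each of these primes and apply the Chinese remainder theorem. For product (ii) we then add up the results of the blocks, which takes $xz\le z^C$ additions per block.

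The terms of $T$ that involve $|W|$ and $n$ are additive over the blocks. The terms $z^C$ sum to at most $n+z^C$. This gives the stated running time.
\end{proof}

\section{Fully Sparse Matrix Multiplication}\label{sec:fsmm}

We first treat products whose whole output is small, and then apply compressed sensing.

\subsection{Products with a Small Output}

\begin{proposition}\label{prop:small}
Let $\eps\in(0,1]$ be a constant, and let $C$ be as in Theorem~\ref{thm:batch}. Let $A\in\Z^{x\times y}$ and $B\in\Z^{y\times z}$ satisfy $\nnz A+\nnz B\le m$ and $xz\ge2$. Define $s$ by
\[
\log s=\frac{\log x\cdot\log z}{\log x+\log z}.
\]
Then $s\le(xz)^{1/4}$, and $AB$ can be computed deterministically in time $\Ot(ms(xz)^\eps+(xz)^C)$.
\end{proposition}

\begin{proof}
The bound on $s$ is the inequality $4\log x\log z\le(\log x+\log z)^2$. By transposing, we may assume that $x\le z$. Set $\tau:=\log z/\log(xz)$, so that $x^\tau=z^{1-\tau}=s$.

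Call $k\in[y]$ \emph{light} if column $k$ of $A$ has at most $s$ non-zero entries, and \emph{heavy} otherwise. By Proposition~\ref{prop:naive}, the contribution of the light indices to $AB$ takes time $\Ot(ms)$.

There are $n\le m/s$ heavy indices. Write the corresponding columns of $A$ as the rows of a dense matrix $V$. It has $nx\le nx^\tau z^{1-\tau}\le ms$ entries. Let $B'$ consist of the corresponding rows of $B$. The contribution of the heavy indices is $V^TB'$, and Theorem~\ref{thm:batch}(ii) computes it in time
\[
\Ot\bigl((m+ns)\,s\,z^\eps+z^C\bigr)=\Ot(msz^\eps+z^C).\qedhere
\]
\end{proof}

\subsection{Deterministic FSMM}

The next lemma is the reduction of~\cite{Gra26}, stated for running times of our form.

\begin{lemma}\label{lem:reduce}
Let $\gamma\in[0,1]$, $\alpha\in(0,1]$, and $C\ge1$ be constants. Suppose that integer products with at most $m$ non-zero input entries and an $x\times z$ output can be computed deterministically in time $\Ot(m(xz)^\gamma+(xz)^C)$. Then $\FSMM$ over the integers or over a finite field can be solved deterministically in time $\Ot(\mi\mo^{\gamma+\alpha}+\mo^{2C})$.
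\end{lemma}

\begin{proof}
After deleting unused indices and padding, we may assume that $A$ and $B$ are $\mi\times\mi$. Apply Theorem~\ref{thm:graia} with $N=\mi$ and $K=\mo$. For each $i$,
\[
H_i(AB)G_i^T=(H_iA)(BG_i^T).
\]
By Proposition~\ref{prop:naive}, the two factors on the right have $\Ot(\mi)$ non-zero entries and take time $\Ot(\mi)$ to compute. Their product has $\Ot(\mo^{1+\alpha})$ positions. Over the integers, the hypothesis computes it within the claimed time, because $(1+\alpha)\gamma\le\gamma+\alpha$. Over a field of order $p^e$, we expand both factors in a basis over $\F_p$ and lift the coordinates to integers. This gives $e^2$ integer products that are at least as sparse.

We then recover $AB$ using Theorem~\ref{thm:graia}. In the integer case we run the recovery modulo $2\mi U^2+1$. This determines $AB$ and keeps the cost of each ring operation polylogarithmic.
\end{proof}

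\begin{proof}[Proof of Theorem~\ref{thm:fsmm}]
Proposition~\ref{prop:small}, applied with $\eps/2$, gives the hypothesis of Lemma~\ref{lem:reduce} for $\gamma=1/4+\eps/2$. (The case $xz=1$ is a single inner product.) Now take $\alpha=\eps/2$.
\end{proof}

\subsection{The Remaining Hard Case}

The inequality $s\le(xz)^{1/4}$ is tight only when $x=z$. As a result, improving on $1/4$ is equivalent to improving the bound for one familiar problem.

\begin{proposition}\label{prop:gram}
The following are equivalent for deterministic algorithms over the integers.
\begin{enumerate}
\item For some constant $c>0$, $\FSMM$ can be solved in time $\Ot(\mi\mo^{1/4-c}+\poly(\mo))$.
\item For some constant $c>0$, the Gram matrix $X^TX$ of any matrix $X$ with $d$ columns can be computed in time $\Ot(\nnz X\,d^{1/2-c}+\poly(d))$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first statement gives the second with $\mo=d^2$. Conversely, assume the second with $c\le1/2$. Consider a product $AB$ with an $x\times z$ output, where $x=z^\xi$ and $\xi\in[0,1]$.

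If $\xi\ge1-c$, we read $AB$ off the Gram matrix of $(A^T\ \ B)$, which has at most $2z$ columns. The cost per input entry is $\Ot((xz)^{\gamma_1})$, where $\gamma_1:=(1/2-c)/(2-c)$. If $\xi<1-c$, we use Proposition~\ref{prop:small}. There $\log s/\log(xz)=\xi/(1+\xi)^2$, which is at most $\gamma_2:=(1-c)/(2-c)^2$. Both $\gamma_1$ and $\gamma_2$ are less than $1/4$. The first statement follows from Lemma~\ref{lem:reduce} for small enough $\eps$ and $\alpha$.
\end{proof}

We leave open whether these statements hold.

\section{Further Applications}\label{sec:apps}

\subsection{Direct Sums of Linear Data Structures}

A \emph{linear data structure} over $\F_2$ with space $S$ and $t$ probes stores $S$ linear forms in its input, and answers each query by adding at most $t$ of them.

\begin{corollary}
Let $x\ge2$ and $z=x^2$, and consider queries for the entries of $vM$, where $M\in\F_2^{x\times z}$ is fixed and $v$ is the input.
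\begin{enumerate}
\item For all but a $2^{-xz/4}$ fraction of matrices $M$, a linear data structure for one vector with space at most $z/2$ needs more than $x/(4\log z)$ probes.
\item For every $M$ and all constants $\tau,\eps\in(0,1]$, there is a linear data structure for $\poly(x)$ vectors with space $O(x^{2-\tau+\eps})$ per vector and $O(x^{\tau+\eps})$ probes.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part is the usual counting argument. A data structure for one vector determines $M$, and there are at most $2^{xS}(S+1)^{tz}$ of them. For $S=\lfloor z/2\rfloor$ and $t\le x/(4\log z)$, this is at most $2^{3xz/4}$.

For the second part we may assume that $x$ is large. Apply Theorem~\ref{thm:ds} with $\eps/4$, taking $Q$ to be a power of two. Store each table entry by its $\log Q$ coordinates over $\F_2$. These are linear forms over $\F_2$ in the input, and each answer is linear over $\F_2$ in the coordinates of the entries it uses.
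\end{proof}

\subsection{Text-to-Pattern Hamming Distances}

We split the letters by frequency, following Abrahamson~\cite{Abr87}, and apply Theorem~\ref{thm:batch} to the frequent ones.

\begin{corollary}
For every constant $\eps>0$, the Hamming distances between a pattern $P$ of length $d$ and all length-$d$ substrings of a text of length $n\ge d$ can be computed deterministically in time
\[
\Ot\bigl(nd^{(3-\sqrt5)/2+\eps}+\poly(d)\bigr).
\]
\end{corollary}

\begin{proof}
It suffices to count the matches at each alignment. Let $\alpha:=(\sqrt5-1)/2$, and call a letter \emph{frequent} if it occurs more than $d^{1-\alpha}$ times in $P$. Enumerating the matches of all other letters takes time $\Ot(nd^{1-\alpha})$.

Pad the set of frequent letters to size $\lceil d^\alpha\rceil$. Index positions from $0$, and cover the text by $\lceil n/d\rceil$ windows of length $2d$ that start at the multiples of $d$. Index the columns of $B$ and $M$ by pairs $(e,\sigma)$, where $0\le e<2d$ and $\sigma$ is frequent. Let $B[i,(e,\sigma)]$ indicate that window $i$ has letter $\sigma$ at position $e$. For $0\le k<d$, let $M[k,(e,\sigma)]$ indicate that $0\le e-k<d$ and $P[e-k]=\sigma$. Then $(BM^T)[i,k]$ counts the frequent matches at offset $k$ in window $i$.

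Here $x=d$, $z=\Theta(d^{1+\alpha})$, and $\nnz B=O(n)$. For $\tau:=\alpha/(1+\alpha)$ we have $z^{1-\tau}=O(d)$. So Theorem~\ref{thm:batch}(iii), with a small enough constant in place of $\eps$, computes $BM^T$ in time $\Ot(nd^{\tau+\eps}+\poly(d))$. Finally, $\tau=1-\alpha=(3-\sqrt5)/2$.
\end{proof}

\subsection{Min-Plus Products}

The $(\min,+)$ product is defined by $(A\star B)[i,j]:=\min_k(A[i,k]+B[k,j])$. We use bit scaling and hashing modulo a prime, as in the reductions of~\cite{VX20,AV26}.

\begin{corollary}
Let $\eps>0$ be a constant, and let $A$ and $B$ be $n\times d$ and $d\times d$ matrices with entries in $\{0,\ldots,U\}$. There is a randomized algorithm that computes $A\star B$ with high probability in time
\[
\Ot\bigl(nd^{2\sqrt2-1+\eps}+\poly(d)\bigr).
\]
\end{corollary}

\begin{proof}
Each entry of $A\star B$ exceeds twice the corresponding entry of $\lfloor A/2\rfloor\star\lfloor B/2\rfloor$ by $0$, $1$, or $2$. By recursion, it therefore suffices to run $O(\log U)$ tests of the following kind: given targets $c_{ij}=O(U)$, decide for every $(i,j)$ whether $A[i,k]+B[k,j]=c_{ij}$ for some $k$.

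Let $\kappa:=\sqrt2-1$ and $K:=\lceil d^\kappa\rceil$. Split the indices $k$ into $O(d^{1-\kappa})$ groups of size at most $K$, and treat each group separately. If the equation for $(i,j)$ has no solution in the group, then it has a solution modulo at most $O(K\log U)$ primes. Choose $p$ uniformly from the first $\Theta(K\log U)$ primes, with a large enough constant. Then $p=\Ot(K)$, and a false solution appears with probability at most $1/2$. We repeat with $O(\log(ndU))$ independent primes, and accept $(i,j)$ for this group if every prime gives a solution. By a union bound, all answers are correct with high probability.

For one group and one prime, let $\rho$ and $\sigma$ range over the residues modulo $p$. Let $V[i,(k,\rho)]$ indicate that $A[i,k]\equiv\rho$, and let $M[(k,\rho),(j,\sigma)]$ indicate that $\rho+B[k,j]\equiv\sigma$. The number of solutions modulo $p$ is $(VM)[i,(j,c_{ij}\bmod p)]$. So we need $nd$ entries of a product with $x\le Kp$ and $z=dp$.

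For $\tau:=\kappa/(1+\kappa)$ we have $z^{1-\tau}=\Ot(d)$ and $x^\tau=\Ot(d^{2\kappa\tau})$. Theorem~\ref{thm:batch}(i), with a small enough constant in place of $\eps$, takes time $\Ot(nd^{1+2\kappa\tau+\eps}+\poly(d))$. Summing over the groups gives the exponent $2-\kappa+2\kappa\tau=2\sqrt2-1$.
\end{proof}

\begin{thebibliography}{BGGW25}

\bibitem[ABFK24]{ABFK24}
A.~Abboud, K.~Bringmann, N.~Fischer, and M.~K\"unnemann. The time complexity of fully sparse matrix multiplication. In \emph{SODA}, 2024.

\bibitem[Abr87]{Abr87}
K.~Abrahamson. Generalized string matching. \emph{SIAM J. Comput.}, 16(6), 1987.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[BGGW25]{BGGW25}
H.~Bennett, K.~Gajulapalli, A.~Golovnev, and E.~Warton. Output-sparse matrix multiplication using compressed sensing. arXiv:2508.10250, 2025.

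\bibitem[BS83]{BS83}
W.~Baur and V.~Strassen. The complexity of partial derivatives. \emph{Theoret. Comput. Sci.}, 22(3), 1983.

\bibitem[CJVX23]{CJVX23}
T.~M. Chan, C.~Jin, V.~Vassilevska Williams, and Y.~Xu. Faster algorithms for text-to-pattern Hamming distances. In \emph{FOCS}, 2023.

\bibitem[Fre79]{Fre79}
R.~Freivalds. Fast probabilistic algorithms. In \emph{MFCS}, 1979.

\bibitem[Gra26]{Gra26}
O.~Graia. Optimal deterministic fully sparse matrix multiplication. arXiv:2608.18496, 2026.

\bibitem[Gus78]{Gus78}
F.~G. Gustavson. Two fast algorithms for sparse matrices: Multiplication and permuted transposition. \emph{ACM Trans. Math. Softw.}, 4(3), 1978.

\bibitem[IKOS04]{IKOS04}
Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, and A.~Sahai. Batch codes and their applications. In \emph{STOC}, 2004.

\bibitem[KL26]{KL26}
S.~R. Karingula and S.~Lovett. A simplified proof of polynomial improvements for 3SUM and APSP. arXiv:2610.15663, 2026.

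\bibitem[Li26]{Li26}
B.~Li. Semidirect sums of tensors and the matrix multiplication exponent. arXiv:2611.04175, 2026.

\bibitem[LR83]{LR83}
G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23(2), 1983.

\bibitem[Maj26]{Maj26}
R.~Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

\bibitem[Ope26]{Ope26}
OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Sch81]{Sch81}
A.~Sch\"onhage. Partial and total matrix multiplication. \emph{SIAM J. Comput.}, 10(3), 1981.

\bibitem[Str87]{Str87}
V.~Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.}, 375/376, 1987.

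\bibitem[Uhl74]{Uhl74}
D.~Uhlig. On the synthesis of self-correcting schemes from functional elements with a small number of reliable elements. \emph{Math. Notes}, 15(6), 1974.

\bibitem[VX20]{VX20}
V.~Vassilevska Williams and Y.~Xu. Monochromatic triangles, triangle listing and APSP. In \emph{FOCS}, 2020.

\bibitem[YZ05]{YZ05}
R.~Yuster and U.~Zwick. Fast sparse matrix multiplication. \emph{ACM Trans. Algorithms}, 1(1), 2005.

\end{thebibliography}
\end{document}
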